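# Weak dynamic scaling in a one-dimensional driven coupled-field model: Proof of the logarithmic correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the lattice model of Lahiri and Ramaswamy at equal sublattice densities, where Das, Basu, Barma and Ramaswamy observed two coupled kinematic waves with different dynamic exponents. For every density and every nonzero asymmetry, we prove that the height variance of the slowly spreading mode is of exact order $t^{1/2}(\log t)^{1/4}$. Its Laplace-transformed diffusivity is of exact order $|\log\lambda|^{1/2}$, while away from half filling that of the other mode diverges at least as a power. We also obtain the amplitude of the logarithm, with a relative error that vanishes with the asymmetry, uniformly in $\lambda$. This amplitude does not depend on the density. The proof uses a spatial coordinate carried by the other mode, in which a corrected field is built one scale at a time.

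## I. INTRODUCTION

### A. Background

A one-dimensional driven system with two conserved densities carries two kinematic waves. In its own rest frame, each spreads over a distance $t^{1/z}$. Das, Basu, Barma and Ramaswamy [1] found that the two exponents can differ although neither field is autonomous, an instance of *weak dynamic scaling*. For the model of Ref. [2] at equal sublattice densities, their simulations and one-loop calculation gave $z_+=3/2$ and $z_-=2$. The simulations also suggested that the height variance of the $-$ mode grows as $t^{1/2}(\log t)^{1/4}$, the law predicted for a single field with a cubic current [3]. Their calculation omitted the cubic terms and does not give this logarithm.

Nonlinear fluctuating hydrodynamics has since classified such systems by their quadratic couplings [4,5], and has been applied to this model [6]. It is not rigorous, and it assigns the $-$ mode to the diffusive class. For a two-lane model whose currents include the present ones, logarithmic corrections were not expected [5].

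Much less has been proved. A diffusive mode coexisting with a stochastic Burgers mode has been derived when the asymmetry vanishes with the scale [7]. At fixed asymmetry, the best published bounds we know for a cubic current concern a single field. They place its diffusivity between $\log\log(1/\lambda)$ and $\log(1/\lambda)$ [8]. Sharp logarithms are known for single fields in two dimensions [9].

The coupled problem is harder than one with only a marginal nonlinearity. The $-$ current contains the product of the two modes, which is relevant by power counting, and the $+$ mode is itself strongly nonlinear at large scales.

### B. Results

We use one chain of spins $s_x=\pm1$, whose even and odd sites form the two sublattices. On the pairwise-balance line of Ref. [1], the only move $\pi_x$ exchanges $s_{x-1}$ and $s_{x+1}$, at rate $r_x/4$ with

$$r_x=1+\tfrac\epsilon2 s_x(s_{x+1}-s_{x-1}),\qquad 0<\epsilon\le1. \tag{1}$$

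In the notation of Ref. [1], $\epsilon=(p_2-p_1)/(p_2+p_1)$ and $p_1+p_2=1/2$. The system is in the product steady state with density $\rho\in(0,1)$ on both sublattices, with expectation $\mathsf E$. Put

$$m=2\rho-1,\quad q=\sqrt{1-m^2},\quad b=m/q,\quad \xi_x=(s_x-m)/q .$$

The modes are $\phi^+_x=\xi_x$ and $\phi^-_x=(-1)^{x+1}\xi_x$, with speeds $c_+=-\frac\epsilon2(1-3m^2)$ and $c_-=\frac\epsilon2(1+m^2)$. Their diffusivities are

$$D_\pm(\lambda)=\frac{\lambda^2}{2}\int_0^\infty e^{-\lambda t}\sum_x(x-c_\pm t)^2\,\mathsf E[\phi^\pm_x(t)\phi^\pm_0(0)]\,dt .$$

The height of the $-$ mode satisfies $h(x+1,t)-h(x,t)=\phi^-_x(t)$ and $h(0,0)=0$, and the move $\pi_x$ changes it only at $x$ and $x+1$. (Ref. [1] monitors a variant measured from a tagged particle.) We write $\asymp$ for upper and lower bounds with constants depending on $\rho$ and $\epsilon$.

**Result I.** *For all $\rho$ and $\epsilon$, and all large $t$,*

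$$\mathsf E\,h(\lfloor c_-t\rfloor,t)^2\asymp t^{1/2}(\log t)^{1/4}.$$

**Result II.** *For all $\rho$ and $\epsilon$, $D_-(\lambda)\asymp(\log\lambda^{-1})^{1/2}$ as $\lambda\to0$. Moreover, for every $\rho$,*

$$\lim_{\epsilon\to0}\ \sup_{0<\lambda\le1}\left|\frac{D_-(\lambda)}{\big(1+\frac{\sqrt3}{4\pi}\epsilon^2\log\lambda^{-1}\big)^{1/2}}-1\right|=0. \tag{2}$$

**Result III.** *If $\rho\ne1/2$, then $D_+(\lambda)\ge c\lambda^{-1/4}$ for small $\lambda$. If $\rho=1/2$, then $D_+=D_-$.*

Away from half filling, then, $z_-=2$ while $z_+\le8/5$, so weak dynamic scaling holds at fixed asymmetry. Results I and II are the main contribution. Result III adapts the argument of Ref. [10]. We do not prove that $z_+=3/2$, nor that $D_-/\sqrt{\log\lambda^{-1}}$ has a limit at fixed $\epsilon$.

The coordinate we use is a lattice version of the Lagrangian coordinate of gas dynamics. Building an approximate corrector scale by scale follows work on a particle in a random flow [11], where a formula of the same shape as Eq. (2) appears.

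Section II sets up the model, and Sec. III introduces the new coordinate. Section IV constructs the corrected field. Section V derives the three results, and Sec. VI summarizes.

## II. THE LATTICE MODEL

### A. Steady state and currents

We work on a ring of $2\mathcal N$ sites, much longer than every other length. All estimates are uniform in $\mathcal N$, which is sent to infinity first.

Let $\eta_x=\xi_{x-1}-\xi_{x+1}$, and define $\mathsf d_xF$ by $F\circ\pi_x-F=2\eta_x\mathsf d_xF$. Since $\xi_x^2=1-2b\xi_x$, the generator $L=S+\epsilon A$ is

$$LF=\sum_x(\tfrac12\eta_x+\epsilon I_x)\,\mathsf d_xF,$$

$$I_x=-\tfrac q4s_x\eta_x^2=-\tfrac{q^2}2(b+\xi_x)\big[1-b(\xi_{x-1}+\xi_{x+1})-\xi_{x-1}\xi_{x+1}\big]. \tag{3}$$

Because $\sum_xr_x$ is constant, product measures with any two sublattice densities are stationary. Under each of them, $S$ is symmetric and $A$ is antisymmetric. A $\pi_0$-invariant function that matters only where $\eta_0\neq0$ is regarded as independent of $s_{\pm1}$.

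Let $\tau_x$ be the shift. For a local function $g$ put

$$\Sigma g=\sum_x(-1)^x\tau_xg,\qquad \mathsf Dg=\mathsf d_0\Sigma g,\qquad \langle\!\langle f,g\rangle\!\rangle=\frac{\mathsf E[\Sigma f\,\Sigma g]}{2\mathcal N}.$$

We write $f\equiv g$ when $\Sigma f=\Sigma g$. For the $+$ mode the sign $(-1)^x$ is omitted. Then

$$Lg\equiv(\tfrac12\eta_0+\epsilon I_0)\mathsf Dg,\qquad \langle\!\langle\tfrac12\eta_0V,g\rangle\!\rangle=-\mathsf E[V\,\mathsf Dg], \tag{4}$$

where $V$ is independent of $s_{\pm1}$. Since $\eta_0\equiv0$, we have $\mathsf E\,\mathsf Dg=0$.

Let $\|\cdot\|$ be the $L^2$ norm. Put $\|g\|_H^2=\lambda\langle\!\langle g,g\rangle\!\rangle+\|\mathsf Dg\|^2$, with dual norm $\|\cdot\|_{H^*}$. Let $\hat I$ be the part of $I_0$ of degree at least two in $\xi$. The Green–Kubo formula and its variational form [8] read

$$\frac{D_\pm-1}{\epsilon^2}=\langle\!\langle\hat I,(\lambda-L)^{-1}\hat I\rangle\!\rangle=\sup_g\big\{2\langle\!\langle\hat I,g\rangle\!\rangle-\|g\|_H^2-\epsilon^2\|Ag\|_{H^*}^2\big\}. \tag{5}$$

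The right side decreases with $\epsilon$. Replacing $g$ by $g/\epsilon^2$ shows that $D_\pm$ increases with $\epsilon$. Hence, for $\epsilon_0\le\epsilon$,

$$1\le\frac{D_\pm(\lambda;\epsilon)}{D_\pm(\lambda;\epsilon_0)}\le(\epsilon/\epsilon_0)^2. \tag{6}$$

### B. Continuum equations and kinematic waves

This subsection is heuristic and is not used in the proofs. By Eq. (3), the coarse-grained $-$ current is

$$c_-\phi^-+\tfrac{\epsilon q^2}{2}\big[2b\,\phi^+\phi^-+(\phi^+)^2\phi^--(\phi^-)^3\big].$$

The $+$ current contains $-\frac12\epsilon q^2b(\phi^-)^2$, and $c_--c_+=\epsilon q^2$. A $-$ wave therefore drags along a disturbance $\phi^+=-\frac b2(\phi^-)^2$.

Inserting this changes the cubic coefficient from $-\epsilon q^2/2$ to $-\epsilon q^2(1+b^2)/2=-\epsilon/2$. This is why the density is absent from Eq. (2). The next section carries out the elimination exactly.

## III. A FRAME CARRIED BY THE + MODE

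### A. The tiling

Give site $x$ a tile of length

$$a_x=1-b\xi_x=1/(1+ms_x),$$

and lay the tiles around a circle. The move $\pi_x$ interchanges tiles $x\pm1$ and leaves everything outside the three tiles in place.

Mark a point on the circle, and let $X_x$ be the position of the left end of tile $x$, measured from the mark. Let $T_y$ move the mark by $y$, with generator $\partial$. We let the mark drift, so that the generator becomes

$$\mathcal L=L+\tfrac\epsilon2\partial .$$

The product measure times $dy/2\mathcal N$ is a stationary probability, with expectation $\mathbb E$. Under it the spins are independent, the marked tile is size-biased, and $\mathbb E\sum_xF(X_x,\tau_xs)=\int\mathsf EF(y,s)\,dy$. The symmetric part of $\mathcal L$ is $S$.

Since $qs_xa_x=\xi_x$, the two modes become

$$Y^+(\varphi)=q\sum_xs_x\int_{X_x}^{X_{x+1}}\!\varphi,\qquad Y^0(\varphi)=q\sum_x(-1)^{x+1}s_x\int_{X_x}^{X_{x+1}}\!\varphi .$$

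Put $a_\pm=1/(1\pm m)$. The move $(+,s_x,-)\to(-,s_x,+)$ changes the first moments of these fields by $4qa_+a_-$ and $(-1)^x2qa_x(a_++a_-)$, respectively. Thus $\mathsf d_xY^+$ and $(-1)^x\mathsf d_xY^0$ are integrals of $\varphi'$ against bounded measures on the three tiles, of masses $1$ and $a_x$.

The $-$ current in this frame is therefore

$$a_0I_0=-\tfrac14\xi_0\eta_0^2\equiv-\tfrac12\xi_0+\tfrac12\xi_{-1}\xi_0\xi_1. \tag{7}$$

It has no quadratic term, and the drift of the mark cancels its linear term.

### B. Flows and densities

A *flow* is a family $J=(J_x)$ with $J_x$ invariant under $\pi_x$. Put

$$\operatorname{div}J=\tfrac12\sum_x\eta_xJ_x,\qquad \langle J,J'\rangle=\mathbb E\sum_x\tfrac12\eta_x^2J_xJ'_x,\qquad \|J\|^2=\langle J,J\rangle.$$

Then $Sf=\operatorname{div}\mathsf df$ and $\mathbb E[f\operatorname{div}J]=-\langle\mathsf df,J\rangle$. The product rules are

$$\begin{aligned}Z\operatorname{div}J&=\operatorname{div}(\tilde ZJ)-\tfrac12\sum_x\eta_x^2J_x\,\mathsf d_xZ,\\ \mathcal L(fg)&=f\mathcal Lg+g\mathcal Lf+\Gamma(f,g),\end{aligned} \tag{8}$$

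where $\tilde Z_x=Z+\eta_x\mathsf d_xZ$ and $\Gamma(f,g)=\sum_xr_x\eta_x^2\,\mathsf d_xf\,\mathsf d_xg$.

A *density* $\mu$ of range $R$ attaches to each tile $x$ a signed measure $\mu_x$ lying within distance $R$ of it. Relative to the tile, this measure is a fixed function of the spins $s_{x+z}$, $|z|\le R$. We put

$$\mu[\psi]=\sum_x(-1)^x\int\psi\,d\mu_x .$$

The mass $\bar\mu$ of $\mu_0$ is a local function. We write $|\mu|_p$ for the $L^p$ norm of the total variation, and $|\mu|=|\mu|_2$. Densities arise in three ways.

(i) A local function $g$ gives $\mu_x=\tau_xg\,\delta_{X_x}$.

(ii) Let $f$ depend on the tiles near the mark, and be *odd*, meaning that it changes sign when all labels are shifted by one. It gives $f[\psi]=\int\psi(y)T_yf\,dy$, with $|f|\le C\|f\|$.

(iii) A *flow density* $\mathsf J$ has $\mathsf J_x$ invariant under $\pi_x$, and defines the flow $\mathsf J[\psi]_x=(-1)^x\int\psi\,d\mathsf J_x$. An odd flow $J$ of range $R$ about the mark gives the flow density $T_yJ_0\,dy$, with $|\mathsf J|\le C\sqrt R\,\|J\|$. For any density, $\mathsf d(\mu[\psi])$ comes from a flow density $\mathsf d\mu$ of mass $\mathsf D\bar\mu$.

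A test function *of scale* $\ell$ has the form $\varphi=\ell^{-1/2}\varphi_*(\cdot/\ell)$, with $\varphi_*$ smooth and compactly supported. For a flow density of range $R$, Taylor's formula gives, in $L^2$,

$$\mathsf J[\varphi']_x=(-1)^x\varphi'(X_x)\,\tau_x\bar{\mathsf J}+O(R\ell^{-5/2}|\mathsf J|). \tag{9}$$

We write $O_*(a)$ for a quantity whose $L^p$ norm is at most $Cp^Ca$ for all $p\ge2$. By hypercontractivity, a polynomial of bounded degree in $\xi$ is $O_*$ of its $L^2$ norm.

**Lemma 1.** *Let $\psi$ be supported in $[-C\ell,C\ell]$, with $|\psi|\le1$ and $|\psi'|\le1/\ell$. If $\mu$ has range $R\le C\ell$, then for $p\ge 2$*

$$\|\mu[\psi]\|_p\le Cp\sqrt{R\ell}\,|\mu|_p .$$

*The same holds without the signs $(-1)^x$, after subtracting $\mathsf E\bar\mu\int\psi$.*

*Proof.* Label the marked tile 0. The terms with $|x|\le2R$ contribute at most $CR|\mu|_p$. For $x>2R$, replace $\int\psi\,d\mu_x$ by $\psi(X_{x-R-1})\tau_x\bar\mu$, at the same total cost.

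After $\bar\mu$ is centered, each residue class modulo $2R+2$ is a martingale with $O(\ell/R)$ terms, and Burkholder's inequality gives the bound. The left side is treated in the same way. For the mean, use $\sum(-1)^x\psi(X_x)=O(1)$ and $\sum\psi(X_x)=\int\psi+b\sum\xi_x\psi(X_x)+O(1)$. ∎

The same martingale argument shows that, for $\varphi$ of scale $\ell$ and $X_0=O(\ell)$,

$$Y^+(\varphi)=\sum_x\phi^+_x\,\varphi(X_0+x)+O_*(\ell^{-1/2}), \tag{10}$$

and likewise for $Y^0$ with $\phi^-$.

Call a function $V$ of the spins other than $s_{\pm1}$ *$n$-exchangeable* if it is invariant under $\pi_z$ for $|z|\le n$, $z\neq0,\pm2$. Let $\mathcal F_R$ be generated by the spins in $[-R,R]$. Then

$$\|\mathsf E[V|\mathcal F_R]-\mathsf EV\|\le C\sqrt{R/n}\,\|V\|. \tag{11}$$

Indeed, expand $V$ in monomials of $\xi$. At most a fraction $CR/n$ of the orbit of any nonconstant monomial lies in $[-R,R]$.

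**Lemma 2.** *Let $\mu$ have range $R$ and lie within $C\sqrt R$ of its tile. Suppose that $\Sigma\bar\mu$ has mean zero at all sublattice densities. Then*

$$\mu[\psi]=\operatorname{div}\mathsf K[\psi]+\mu'[\psi'],\qquad |\mathsf K|\le CR^{3/2}|\mu|,\qquad |\mu'|\le CR^{1/2}|\mu|,$$

*where $\mathsf K$ and $\mu'$ have range $CR$. In addition:*

*(a) $\mathsf K_0$ consists of atoms at the points $X_z$. For $n\le R$, their masses can be made $n$-exchangeable by changes whose $L^2$ norms sum to at most $CnR^{1/2}|\mu|$.*

*(b) Supremum norms grow by at most $R^C$.*

*(c) If $\bar\mu$ is a polynomial of bounded degree, so are the masses of the atoms.*

*The lemma also holds without the signs, if $\bar\mu$ itself has mean zero at all densities.*

*Proof.* Move the mass of $\mu_0$ to $X_0$. In the signed case, also replace $\bar\mu$ by $e=(\bar\mu-\tau_1\bar\mu)/2$; otherwise put $e=\bar\mu$. Both changes are of the form $\mu'[\psi']$.

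The function $e$ has mean zero at all densities. It therefore has mean zero in every sector of fixed particle numbers in a box $B$ of length $CR$ containing its support. Let $\Pi_z$ be the projection onto $\pi_z$-odd functions if $z\pm1\in B$, and let $\Pi_z=0$ otherwise. We can solve $e=-\frac12\sum_z\Pi_zf$, which gives $e=\frac12\sum_z\eta_zJ_z$ with $J_z=\mathsf d_zf$.

The projections commute unless $|z-z'|=2$, and $\Pi_z\Pi_{z\pm2}\Pi_z=\frac14\Pi_z$ when both are nonzero. Expanding the square, as in the Bochner method [12], gives

$$4\|e\|^2\ge\tfrac12\sum_z\big(\|\Pi_zf\|-\|\Pi_{z+2}f\|\big)^2+\sum_{|z-z'|\ne0,2}\|\Pi_z\Pi_{z'}f\|^2 .$$

The first sum yields $\|J_z\|\le C\sqrt R\,\|e\|$ for every $z$. Take

$$\mathsf K_0=\sum_z(-1)^z\,\tau_{-z}J_z\;\delta_{X_{-z}}.$$

The points $X_0$ and $X_1$ are not $\pi_0$-invariant, so we move their atoms to $X_{-1}$. This is a further term $\mu'[\psi']$ of the allowed size.

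For (a), discard the $O(n)$ atoms whose $z$ lies within $n+2$ of the boundary of $B$, and average the others over the allowed permutations. Symmetric exclusion on $n$ sites has spectral gap at least $cn^{-2}$ [13]. By the second sum above and Cauchy–Schwarz, the total cost is at most $Cn\sqrt R\|e\|$.

For (b), the same gap gives $\|f\|_\infty\le\|e\|_\infty\int_0^\infty\min(1,2^{CR}e^{-ct/R^2})\,dt\le CR^3\|e\|_\infty$. Finally, (c) holds because permutations preserve degree. ∎

We need one consequence. Let $f$ be a fixed local polynomial with no constant or linear term, and let $\psi=\psi_*(\cdot/\ell)$ with $\psi_*$ smooth and compactly supported. Then

$$\sum_x(\pm1)^x\psi(X_x)\tau_xf=\operatorname{div}J+e,\qquad J_x,\ e=O_*(\ell^{3/8}). \tag{12}$$

To see this, average $f$ over permutations of each sublattice within distance $M=\ell^{1/4}$. The average is $O_*(1/M)$, and Lemma 1 applies to it. Lemma 2 applies to the difference.

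### C. The equation of motion

The factor $a_x$ in $\mathsf d_xY^0$ can be smoothed by a local correction. Let

$$\gamma_N=\xi_0\sum_{z\ge1}\Big(1-\frac{z-1}N\Big)_+\xi_z .$$

Direct computation gives $\mathsf D\gamma_N=\xi_0-\bar\xi^N$. Here $\bar\xi^N$ is linear in the $\xi_z$ with $2\le|z|\le N+1$, with coefficients at most $1/N$ in modulus.

Fix a small $\delta>0$, choose $N$ with $\|b\bar\xi^N\|\le\delta$, and put

$$Y(\varphi)=Y^0(\varphi)+b\gamma_N[\varphi'].$$

Equation (10) holds for $Y$ as well. We have $\mathsf dY(\varphi)=\mathsf G[\varphi']$, where the flow density $\mathsf G$ has mass $\mathcal G_0=1-b\bar\xi^N$. Hence $\mathcal LY(\varphi)=\mathcal Y[\varphi']$, where

$$\mathcal Y[\psi]=\sum_x(\tfrac12\eta_x+\epsilon I_x)\,\mathsf G[\psi]_x-\tfrac\epsilon2Y(\psi). \tag{13}$$

Next we coarse-grain the cubic current. Let $\ell_i=2^i$. Let $\chi$ be a smooth, compactly supported, radial probability density on $\mathbb R^3$, positive on the ball of radius 2, and put $\chi_i=\ell_i^{-3}\chi(\cdot/\ell_i)$.

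Let $w_i^*$ be the average of $\xi_x\xi_y\xi_z$ over odd $x\ne z$ and even $y$, with weights proportional to $\chi_i(x,y,z)$. Put

$$w_i=\tfrac14(w_i^*-\tau_1w_i^*)=O_*(\ell_i^{-3/2}).$$

As a density, $w_i$ is spread about $X_0$ by an even, smooth, compactly supported probability density $\vartheta_i$ of width $\ell_i^{1/2}$. This density comes from the odd function $\hat w_i=\sum_x(-1)^x\vartheta_i(X_x)\tau_xw_i$.

By Eqs. (4) and (7),

$$I_0\mathcal G_0+\tfrac12\xi_0\equiv\tfrac12\xi_{-1}\xi_0\xi_1+bA\gamma_N .$$

At all densities, $\Sigma$ of this expression has the same mean as $\Sigma w_i$. We may therefore apply Lemma 2 to the $\epsilon$-part of Eq. (13) minus $w_0$, and to each $w_i-w_{i+1}$. For every $n$ this gives

$$\mathcal Y[\psi]=\operatorname{div}\Big(\mathsf J_0+\epsilon\sum_{i<n}\mathsf B_i\Big)[\psi]+\epsilon w_n[\psi]+\epsilon\sum_{i\le n}\mu^0_i[\psi']. \tag{14}$$

Here $\mathsf J_0=\mathsf G+O(\epsilon)$. The densities $\mathsf B_i$ and $\mu_i^0$ have range $C\ell_i$, and their total variations are $O_*(1)$ and $O_*(\ell_i^{-1})$, respectively.

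## IV. ANALYTICAL DEMONSTRATION OF THE LOGARITHMIC CORRECTION

### A. The corrected field

Put

$$\Lambda_n=\Big(1+\frac{\sqrt3}{4\pi}\epsilon^2\log\ell_n^2\Big)^{1/2}.$$

Constants may depend on $m$ and $N$, but not on $\epsilon$ or the scale. The constant in $O(\delta)$ is absolute.

**Proposition.** *If $\epsilon$ is small enough, depending on $\delta$ and $m$, then for every $n$ there are densities $u_n,\mu_n$ and a flow density $\mathsf J_n$ such that, for all smooth $\psi$,*

$$\mathcal Y[\psi]+\mathcal Lu_n[\psi]=\operatorname{div}\mathsf J_n[\psi]+\epsilon w_n[\psi]+\sum_{i\le n}\mu_i[\psi']. \tag{15}$$

*Put $\mathcal G_n=\mathcal G_0+\mathsf D\bar u_n$, $\nu_n=\mathsf E\bar{\mathsf J}_n$ and $\mathcal R_n=\bar{\mathsf J}_n-\nu_n$. Then*

$$\|\mathcal G_n\|^2=(1+O(\delta))\Lambda_n,\qquad \nu_n=(1+O(\delta))\Lambda_n,\qquad \|\mathcal R_n\|\le2\delta\Lambda_n^{1/2}. \tag{16}$$

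Thus $\nu_n$ is the diffusivity at scale $\ell_n$, and $\mathcal R_n$ is the part of the flow that it fails to describe.

The proof is by induction. Put

$$j_0=\lceil\epsilon^{-1/2}\rceil,\qquad \Delta_j=\lceil\log^2j\rceil,\qquad j'=j-\Delta_j.$$

For $n\le j_0$ we take $u_n=0$ and use Eq. (14). For $n>j_0$ we carry along the following rough bounds.

(B1) At level $n$, ranges are at most $Cn^4\ell_n$, and total variations are at most $e^{Cn^2}$ pointwise.

(B2) $|\mathsf J_n|+|\mathsf du_n|\le n^C$ and $|\mu_n|\le\ell_n^{-1}$.

(B3) $u_n$ is a sum of densities $v$, of ranges $R_v$, with $\sum_v\sqrt{R_v}\,|v|\le C\epsilon\ell_n$.

Fix $j\ge j_0$, and write $\ell=\ell_j$ and $\Delta=\Delta_j$. A quantity is *negligible* if it is $O(j^{-a})$ for every $a$. This includes $j^C2^{-c\Delta}$, and a negligible quantity is also $O(\epsilon)$. We write $F\approx F'$ if $F-F'=\operatorname{div}J+e$ with $\ell\|J\|+\ell^2\|e\|$ negligible.

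The densities from earlier steps are controlled only in $L^2$ and by (B1). This suffices, because Hölder's inequality with $p=j^2$ gives

$$Z=O_*(1),\quad\|V\|\le1,\quad\|V\|_\infty\le e^{Cj^2}\quad\Longrightarrow\quad\|ZV\|\le Cj^{C'}, \tag{17}$$

with $C'$ depending only on $Z$. We use this repeatedly.

### B. The source at one scale

For product kernels $k=\varphi_1\otimes\varphi_2\otimes\varphi_3$, define

$$Q^-(k)={:}Y(\varphi_1)Y(\varphi_2)Y(\varphi_3){:}\,,\qquad Q^+(k)={:}Y^+(\varphi_1)Y^+(\varphi_2){:}\,Y(\varphi_3).$$

The Wick products use the white-noise covariance. A general smooth kernel is a Fourier series times a cutoff, hence a rapidly convergent sum of products. Our bounds involve finitely many derivatives, so it is enough to prove them for products. Stretching a support by $j^4$ costs only powers of $j$.

By Eq. (10), these Wick products equal the corresponding sums over distinct sites, up to a relative error $O_*(\ell^{-1/2})$. The average $w_j^*$ corresponds to $(Y^++Y)^2(Y^+-Y)$. Also $\sum_x\vartheta_j(X_x)=1+O_*(\ell^{-1/4})$. Hence

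$$\hat w_j=\tfrac12Q^+(\chi_j)-\tfrac12Q^-(\chi_j)+O_*(\ell^{-7/4}).$$

Let $k$ be the decaying solution of

$$\nabla^2k=\tfrac12\ell^{-1/2}(\chi_j-\chi_{j+1}).$$

By Newton's theorem it is compactly supported, and it has the form $\ell^{-3/2}k_*(\cdot/\ell)$. Thus

$$\ell^{-1/2}(\hat w_j-\hat w_{j+1})\approx Q^+(\nabla^2k)-Q^-(\nabla^2k). \tag{18}$$

*Laplacians are divergences.* Let $X_x^*=\frac12(X_{x-1}+X_{x+2})$, which is $\pi_x$-invariant. Define

$$\mathsf d^0_xY(\varphi)=(-1)^x\varphi'(X_x^*),\qquad \mathsf d^0_xY^+(\varphi)=\varphi'(X_x^*).$$

Extend $\mathsf d^0$ to polynomials by the chain rule, symmetrizing the coefficients as in Eq. (8). Summation by parts brings in

$$X^*_{x+1}-X^*_{x-1}=2-\tfrac b2(\xi_{x-2}+\xi_{x-1}+\xi_{x+1}+\xi_{x+2}).$$

With Eq. (12), this gives $\operatorname{div}\mathsf d^0Y(\varphi)=Y(\varphi'')+\operatorname{div}J+e$ with $J_x,e=O_*(\ell^{-17/8})$. The same holds for $Y^+$.

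By Lemma 1 and $\mathsf E\mathcal G_0=1$, the sum $\frac12\sum_x\eta_x^2\,\mathsf d^0_xY(\varphi_1)\,\mathsf d_xY(\varphi_2)$ equals $\int\varphi_1'\varphi_2'+O_*(\ell^{-5/2})$. The same holds for two $+$ fields, while the mixed sums are $O_*(\ell^{-5/2})$. By Eq. (8), $\operatorname{div}\mathsf d^0$ therefore acts on these polynomials as the Ornstein–Uhlenbeck generator:

$$\operatorname{div}\mathsf d^0Q^\pm(k)\approx Q^\pm(\nabla^2k). \tag{19}$$

*The $+$ mode moves away.* Insert Eq. (3) into $\mathcal LY^+(\varphi)$, and treat the nonlinear terms by Eq. (12). The constant and linear parts of $I_x$ contribute $-\frac12\epsilon q^2b^2$ and $-\frac12\epsilon q^2(1-2b^2)$ times $Y^+(\varphi')$. The drift of the mark contributes $-\epsilon/2$ times the same field. Therefore

$$\mathcal LY^+(\varphi)=-\epsilon q^2Y^+(\varphi')+\operatorname{div}J+e,\qquad J_x,\ e=O_*(\ell^{-9/8}). \tag{20}$$

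This crude estimate is all that we need about the dynamics of the $+$ mode.

Put $T=j^4\ell$, $k_t(y_1,y_2,y_3)=k(y_1+t,y_2+t,y_3)$, and

$$\tilde k=\frac1T\int_0^Tk_t\,dt,\qquad \kappa=-\int_0^T(1-t/T)\,k_t\,dt,\qquad g=q^{-2}Q^+(\nabla^2\kappa).$$

Then $k-\tilde k=(\partial_1+\partial_2)\kappa$, and $g=O_*(j^C/\ell)$. Apply the product rules (8), using Eq. (20) for $Y^+$ and Eq. (14) with $n=j$ for $Y$. The result is

$$\mathcal Lg\approx-\epsilon Q^+(\nabla^2k-\nabla^2\tilde k),$$

the error being $j^C\ell^{-1/8}$. Combining this with Eqs. (18) and (19),

$$\mathcal Lg+\epsilon\ell^{-1/2}(\hat w_j-\hat w_{j+1})\approx\epsilon\operatorname{div}\big(\mathsf d^0Q^+(\tilde k)-\mathsf d^0Q^-(k)\big). \tag{21}$$

We now multiply by $\ell^{1/2}$ and pass to densities. Let $K_j(\mathbf y)=\ell^{1/2}\int k(\mathbf y+t(1,1,1))\,dt$. By Eq. (10), the mass of $\ell^{1/2}\mathsf d^0Q^-(k)$ is, up to a negligible error,

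$$\Phi_j=3\sum_{y\ne z;\ y,z\neq\pm1}\partial_1K_j(0,y,z)\,\phi^-_y\phi^-_z,\qquad \|\Phi_j\|\le C .$$

The mass of $\ell^{1/2}\mathsf d^0Q^+(\tilde k)$ is likewise a quadratic polynomial, up to a negligible error. Its coefficients are $O(1/T)$ and occupy $O(T\ell)$ pairs of sites, so its norm is $O(j^{-2})$.

The remainder in Eq. (21) meets the mean-zero condition of Lemma 2, because every other term does. That lemma converts it into a negligible flow density and a $\psi'$ term. Thus

$$\ell^{1/2}\mathcal Lg[\psi]+\epsilon(w_j-w_{j+1})[\psi]=\operatorname{div}\mathsf K^{(1)}[\psi]+\mu^{(1)}[\psi'], \tag{22}$$

where $\bar{\mathsf K}^{(1)}=-\epsilon\Phi_j+O(j^{-2})$, and $\ell|\mu^{(1)}|$ and $\ell^{1/2}|\mathsf dg|$ are negligible.

### C. Dressing the cubic corrector

By polarization, $Q^-(k)$ is a rapidly convergent combination of terms $P(Y)=Y^3-3\|\varphi\|^2Y$, with $Y=Y(\varphi)$ and $\varphi$ of scale $\ell$. Let $U=u_{j'}[\varphi']$, and let $f$ be the same combination of the terms

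$$P(Y)+P'(Y)U .$$

By Lemma 1 and (B3), $\|U\|\le C2^{-\Delta}$. Hence $\|f\|\le C$, and $f$ has range $C\ell$.

Use Eq. (15) at level $j'$, and the flows $\mathsf B_i$ between levels $j'$ and $j$. This gives

$$\mathcal L(Y+U)=\operatorname{div}(J+J^{\rm gap})+e, \tag{23}$$

$$J=\mathsf J_{j'}[\varphi'],\qquad J^{\rm gap}=\epsilon\sum_{j'\le i<j}\mathsf B_i[\varphi'].$$

Here $J_x^{\rm gap}=O_*(\epsilon\Delta\ell^{-3/2})$, and for $Z=O_*(1)$,

$$\|Ze\|\le C\epsilon\ell^{-2}. \tag{24}$$

For $w_j$ and the $\mu^0_i$, this bound is immediate from Lemma 1. For $\mu_i$ with $i>j_0$, use Hölder's inequality with $p=i^2$, and Lemma 1 at the complementary exponent. The contribution is at most $Ci^C\ell_i^{-1/2}\ell^{-2}$, and these sum to $O(\epsilon\ell^{-2})$.

We also use Eq. (14) at the intermediate level $n=j-\lceil\Delta/2\rceil$:

$$\mathcal LY=\operatorname{div}J^0+e^0,\qquad J_x^0=O_*(j\ell^{-3/2}),\qquad e^0=O_*(2^{\Delta/2}\ell^{-2}).$$

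Since $\mathsf d_xY=O(\ell^{-3/2})$, Taylor's formula and Eq. (8) give

$$\mathcal L\big(P+P'U\big)\approx P'\mathcal L(Y+U)+P''\big[\tfrac12\Gamma(Y,Y)+\Gamma(Y,U)\big]+P''U\,\mathcal LY .$$

Now move the factors $P'$ and $P''U$ inside the divergences. Every term containing an undifferentiated $U$ is negligible. This includes $P''Ue^0$, which has relative size $j^C2^{-\Delta/2}$. What remains is

$$\mathcal L(P+P'U)\approx\operatorname{div}\big(\widetilde{P'}(J+J^{\rm gap})\big)+P'e+P''\Theta+O_*(\epsilon\Delta\ell^{-2}), \tag{25}$$

$$\Theta=\tfrac12\Gamma(Y,Y)+\Gamma(Y,U)-\tfrac12\sum_x\eta_x^2\big(J_x\,\mathsf d_xY+J^0_x\,\mathsf d_xU\big).$$

By Eq. (9), up to a negligible multiple of $\ell^{-2}$, $\Theta$ equals $\sum_x\varphi'(X_x)^2\tau_x\theta$. Here $\theta$ has range at most $j^C2^{-\Delta/2}\ell$ and $\|\theta\|\le j^C$. By Lemma 1, $\ell^2(\Theta-\mathbb E\Theta)$ is negligible.

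Stationarity fixes the mean of $\Theta$. Equation (25) also holds for $P=Y^2/2$. Taking its expectation and using Eq. (24) gives $\mathbb E\Theta=O(\epsilon\Delta\ell^{-2})$. So all terms of Eq. (25) outside the divergence have norm $O(\epsilon\Delta\ell^{-2})$.

Sum over the terms of $f$, multiply by $\ell^{1/2}$, and apply Lemma 2 at range $C\ell$ to the remainder. We obtain

$$\ell^{1/2}\mathcal Lf[\psi]=\operatorname{div}\mathsf K^{(2)}[\psi]+\mu^{(2)}[\psi'],\qquad|\mu^{(2)}|\le C\epsilon\Delta/\ell. \tag{26}$$

By Eqs. (9) and (10), up to negligible errors,

$$\bar{\mathsf K}^{(2)}=\Phi_j\bar{\mathsf J}_{j'}+\mathcal M_j,\qquad \ell^{1/2}\mathsf D\bar f=\Phi_j\mathcal G_{j'},\qquad \|\mathcal M_j\|\le C\epsilon\Delta . \tag{27}$$

The term $\mathcal M_j$ collects the flow supplied by Lemma 2 and the contribution of $J^{\rm gap}$. At a negligible cost we may take it to be $n$-exchangeable with $n=\ell_{j-2\Delta}$. For the first part, this is Lemma 2(a).

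For the second part, each atom of $\mathsf B_i$ is multiplied by a quadratic polynomial with coefficients $O(1/\ell)$ and range $C\ell$. Deleting the monomials that meet $[-n-1,n+1]$ changes this polynomial by $O_*(\sqrt{n/\ell})$. Lemma 2(a) and (c) then apply to the atoms.

Finally, multiply Eq. (23) by $Y+U$ and take the expectation. The left side gives $-\|\mathsf d(Y+U)\|^2$. With Eq. (9) and $\mathsf E\mathcal G_{j'}=1$, we find

$$\big|\,\|\mathcal G_{j'}\|^2-\nu_{j'}-\mathsf E[\mathcal G_{j'}\mathcal R_{j'}]\,\big|\le C\epsilon\Delta\,\|\mathcal G_{j'}\|. \tag{28}$$

This ties the diffusivity to the dissipation.

### D. The recursion

Set

$$\alpha_j=\epsilon/\nu_{j'},\qquad u_{j+1}=u_j+\ell^{1/2}(\alpha_jf+g),\qquad \mathsf J_{j+1}=\mathsf J_j+\mathsf K^{(1)}+\alpha_j\mathsf K^{(2)}.$$

Equations (22) and (26) give Eq. (15) at level $j+1$. The choice of $\alpha_j$ cancels the source $-\epsilon\Phi_j$.

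Consequently both $V_j=\mathcal G_j$ and $V_j=\mathcal R_j$ satisfy

$$V_{j+1}=V_j+\alpha_j\Phi_jV_{j'}+\alpha_j(\mathcal M_j-\mathsf E\mathcal M_j)+O(n_j),\qquad n_j=\min(\epsilon,j^{-2}), \tag{29}$$

in $L^2$. The $\mathcal M_j$ term is absent for $\mathcal G$. With $\alpha_j=0$, the same equation holds for $j<j_0$.

*Covariances.* For $0\le i\le\Delta/2$, Riemann sums give $\mathsf E[\Phi_j\Phi_{j-i}]=\sigma_i$ up to a negligible error, where

$$\sigma_i=18\iint\partial_1K_j\,\partial_1K_{j-i}(0,y,z)\,dy\,dz=6\sqrt3\int_{\mathcal P}\nabla K_j\cdot\nabla K_{j-i}.$$

Here $\mathcal P$ is the plane orthogonal to $(1,1,1)$. By scaling, $\sigma_i$ does not depend on $j$, and $|\sigma_i|\le C2^{-i}$.

On $\mathcal P$, the Laplacian of $K_j$ is $(2\sqrt3)^{-1}$ times the difference of two radial probability densities, at scales $\ell_j$ and $\ell_{j+1}$. A sum of $n$ consecutive $K_j$ therefore has gradient of modulus $1/(4\sqrt3\pi r)$ over $n-O(1)$ octaves of the radius $r$. Its Dirichlet integral is $n\log2/(24\pi)+O(1)$. Hence

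$$\sigma:=\sigma_0+2\sum_{i\ge1}\sigma_i=\frac{\sqrt3\log2}{4\pi},\qquad \Lambda_n^2=1+2\sigma\epsilon^2n. \tag{30}$$

*Growth of the norms.* Suppose that $\|V_i\|\le2\Lambda_i^{1/2}$ and $0\le\alpha_i\le2\epsilon/\Lambda_i$ for $i\le j$. We claim that

$$\|V_{j+1}\|^2=(1+\beta_j)\|V_j\|^2+O\big(\Delta^2\epsilon^3\Lambda_j^{-3/2}+\Delta\,n_j\Lambda_j^{1/2}\big), \tag{31}$$

$$\beta_j=\alpha_j\Big(\sigma_0\alpha_j+2\sum_{1\le i<\Delta/2}\sigma_i\,\alpha_{j-i}\Big).$$

The following facts hold up to negligible errors.

(i) $\Phi_j$ has zero conditional mean given $\mathcal F_R$, when $R$ is the range at any level up to $j-\Delta/2+1$.

(ii) For $i<\Delta/2$, the conditional mean of $\Phi_j\Phi_{j-i}$ is $\sigma_i$, given the spins that enter at level $j'$.

(iii) $\mathcal M_j-\mathsf E\mathcal M_j$ is orthogonal to $V_{j-3\Delta}$.

The first two follow by deleting the monomials that meet $[-R,R]$, which changes $\Phi_{j-i}$ by $O_*(\sqrt{R/\ell_{j-i}})$. The third is Eq. (11).

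The quantity $\epsilon\Delta_j\Lambda_j^{-1/2}$ tends to zero with $\epsilon$, uniformly in $j$. With (ii), this shows that each recent increment of $V$ has norm $O(\epsilon\Lambda_j^{-1/2}+n_j)$.

Now square Eq. (29). By (iii), the product of $V_j$ with the $\mathcal M_j$ term involves only $V_j-V_{j-3\Delta}$, and lies within the error in Eq. (31).

In the term $2\alpha_j\mathsf E[V_j\Phi_jV_{j'}]$, write $V_j$ as $V_{j'}$ plus increments. By (i), only the last $\Delta/2$ increments contribute. By (ii), their leading parts give $2\alpha_j\alpha_{j-i}\sigma_i\,\mathsf E[V_{j'}V_{(j-i)'}]$. Similarly, the square of $\alpha_j\Phi_jV_{j'}$ gives $\sigma_0\alpha_j^2\|V_{j'}\|^2$.

Both expectations of $V$ equal $\|V_j\|^2+O(\Delta\epsilon+\Delta n_j\Lambda_j^{1/2})$. Cauchy–Schwarz places all other products within the stated error. This proves Eq. (31).

*Closing the induction.* The errors in Eq. (31), divided by $\Lambda_j$, have sum at most

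$$C\sum_j\big[\Delta_j^2\epsilon^3(1+\epsilon^2j)^{-5/4}+\Delta_jn_j\big]=O(\epsilon^{1/3}).$$

Put $\Pi^*_n=\prod_{i<n}(1+\beta_i)$. As long as $\Pi^*_i$ stays comparable to $\Lambda_i$, we have

$$\|V_n\|^2/\Pi^*_n=\|V_0\|^2+O(\epsilon^{1/3}).$$

Initially $\|\mathcal G_0\|^2=1+O(\delta^2)$ and $\|\mathcal R_0\|\le\delta+O(\epsilon)$. For small $\epsilon$, therefore, $\|\mathcal G_n\|^2=(1+O(\delta^2))\Pi^*_n$ and $\|\mathcal R_n\|^2\le2\delta^2\Pi^*_n$.

Equation (28) now gives $\nu_{j'}=(1+O(\delta))\Pi^*_j$. It follows that

$$\beta_j=(\sigma+O(\delta))\,\epsilon^2/(\Pi^*_j)^2,$$

except during the first $j_0+\Delta_{j_0}$ steps, whose total effect is $O(\epsilon)$. Summing the increments of $(\Pi_j^*)^2$ and using Eq. (30) gives $\Pi^*_n=(1+O(\delta))\Lambda_n$. For small $\delta$, this reproduces the assumptions behind Eq. (31) at the next step, and it proves Eq. (16).

It remains to check the rough bounds.

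For (B1), the ranges are as stated by construction. Each step multiplies supremum norms by at most $\ell_j^C$, by Lemma 2(b).

For (B2), Eqs. (9) and (17) bound the total variation of the new flows by $Cj^{C'}(1+\|\bar{\mathsf J}_{j'}\|+\|\mathcal G_{j'}\|)$ plus negligible terms. Here $C'$ does not depend on the exponent in (B2), and the two masses are $O(j)$. So a fixed exponent suffices. The bound on $\mu_{j+1}=\mu^{(1)}+\alpha_j\mu^{(2)}$ follows from Eqs. (22) and (26).

For (B3), the two new pieces contribute $C\epsilon\ell_j$ and $j^C$. This completes the proof of the Proposition. ∎

## V. DISSIPATION OF THE WAVES AND DYNAMICAL EXPONENTS

### A. The diffusivity of the − mode

Take $\epsilon$ small. If $\lambda>\epsilon^{3/2}$, Eq. (5) gives $D_--1\le C\epsilon^2/\lambda\le C\sqrt\epsilon$, which agrees with Eq. (2).

Otherwise choose $n$ with $\ell_n\le\lambda^{-1/2}<2\ell_n$, and put $N'=\lceil\epsilon/\lambda\rceil$. We return to the lattice by means of

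$$U=\bar u_n+b(\gamma_N-\gamma_{N'}),\qquad \mathsf DU=\mathcal G_n-1+b\bar\xi^{N'}.$$

Equation (15) with $\psi=1$ reads

$$(\tfrac12\eta_0+\epsilon I_0)\mathcal G_n+\tfrac\epsilon2\xi_0\equiv\tfrac12\eta_0\mathcal R_n+\epsilon w_n.$$

Use Eq. (4), and project out the conserved quantity $\Sigma\xi_0$. This gives

$$LU+\epsilon\hat I\equiv\tfrac12\eta_0(\mathcal R_n+b\bar\xi^{N'})+\epsilon w_n+\epsilon b(I_0-\mathsf EI_0)\bar\xi^{N'}.$$

By Eq. (4), the first term on the right has $H^*$ norm at most $2\delta\Lambda_n^{1/2}+C/\sqrt{N'}$. The other two have $\langle\!\langle\cdot,\cdot\rangle\!\rangle$ norms at most $C\epsilon/\ell_n$ and $C\epsilon/\sqrt{N'}$. Their $H^*$ norms are larger by at most $\lambda^{-1/2}$, and so are $O(\sqrt\epsilon)$.

By (B3), $\lambda\langle\!\langle U,U\rangle\!\rangle\le C\epsilon^2+C\lambda(N+N')=O(\epsilon)$. Hence, for small $\epsilon$,

$$\|\epsilon\hat I-(\lambda-L)U\|_{H^*}\le3\delta\Lambda_n^{1/2},\qquad \|U\|_H^2=\Lambda_n-1+O(\delta)\Lambda_n .$$

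Let $v=\epsilon(\lambda-L)^{-1}\hat I$. Antisymmetry of $A$ gives $\|v\|_H^2=D_--1$, and also $\|v-U\|_H\le\|(\lambda-L)(v-U)\|_{H^*}$. Therefore $D_-=(1+O(\delta))\Lambda_n$.

Since $\delta$ is arbitrary, Eq. (2) follows. Equation (6) extends the order $(\log\lambda^{-1})^{1/2}$ to every $\epsilon\in(0,1]$. This proves Result II.

### B. Height fluctuations

Let $\epsilon$ now be arbitrary. Construct $u_n$ for a fixed small $\epsilon_0\le\epsilon$, and put $\varrho=\epsilon/\epsilon_0$. From here on, constants may depend on $\epsilon$ and $\epsilon_0$. The generators are related by

$$\mathcal L_\epsilon=\varrho\,\mathcal L_{\epsilon_0}-(\varrho-1)S .$$

Let $H_t(y)$ interpolate $h(\cdot,t)$ linearly over the tiles, with $y$ measured from the mark. Then $Y^0(\varphi)=-\int\varphi'H$. For $\psi=\ell^{-3/2}\psi_*(\cdot/\ell)$ with $\ell=\ell_j$, put

$$Z_t=-\int\psi H_t+b\gamma_N[\psi]+u_{j'}[\psi].$$

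The last two terms tend to zero in $L^2$ as $j\to\infty$. At asymmetry $\epsilon_0$, the drift of $Z_t$ is the left side of Eq. (15).

Write $\bar{\mathsf J}_{j'}=\nu_{j'}+\mathcal R_{j'}$ in Eq. (23), and treat the constant part as in the derivation of Eq. (19). With Eq. (16), the drift at asymmetry $\epsilon$ is

$$\nu\,Y(\psi')+\operatorname{div}J+e,\qquad \|J\|^2\le C\nu/\ell^2,\qquad\|e\|\le C/\ell^2, \tag{32}$$

where $\nu=\varrho\,\nu_{j'}\asymp\sqrt{\log\ell}$. The martingale part of $Z_t$ has variance at most $Ct\nu/\ell^2$.

Choose $\varphi_*$ of unit $L^2$ norm and $\omega>0$ with $\|\varphi_*''+\omega^2\varphi_*\|\le\omega^2/10$; a long wave packet will do. Put $t_*=\ell^2/(\nu\omega^2)$. By Eq. (16), for each large $t$ there is a $j$ with $t_*\le t\le5t_*$. For this $j$,

$$\ell\asymp t^{1/2}(\log t)^{1/4}.$$

*Upper bound.* Take $\int\psi_*=1$, so that $Z_t=-\ell^{-1/2}H_t(0)+O(1)$ in $L^2$. For a stationary Markov process with Dirichlet form $\mathcal E$, one has [14]

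$$\mathbb E\Big(\int_0^tF\,ds\Big)^2\le Ct\,\sup_f\{2\mathbb E[Ff]-\mathcal E(f)\}.$$

Here $\mathcal E(f)=\|\mathsf df\|^2$, so for $F=\operatorname{div}J$ the supremum is at most $\|J\|^2$. The martingale and the time integral of each term in Eq. (32) are thus $O(1)$. Hence $\|H_t(0)-H_0(0)\|\le C\sqrt\ell$.

*Lower bound.* Take $\psi=\varphi'$ with $\varphi=\ell^{-1/2}\varphi_*(\cdot/\ell)$. Then $Z$ is a function of the current state, and $\|Z\|\to1$. Equation (32) becomes

$$\mathcal LZ=-Z/t_*+\operatorname{div}J+e',\qquad \|J\|^2\le C/t_*,\qquad t_*\|e'\|\le\tfrac1{10}+o(1).$$

Let $f_s=e^{s\mathcal L^*}Z$ and $C_Z(s)=\mathbb E[f_sZ]$, so that $C_Z'(s)=\mathbb E[f_s\,\mathcal LZ]$. Integrating and using Cauchy–Schwarz,

$$C_Z(t)\le e^{-1}+\tfrac1{10}+o(1)+C\Big(\int_0^t\mathcal E(f_s)\,ds\Big)^{1/2}.$$

Put $d=C_Z(0)-C_Z(t)=\frac12\|Z_t-Z_0\|^2$. Then $2\int_0^t\mathcal E(f_s)\,ds=\|Z\|^2-\|f_t\|^2\le2d$. It follows that $d+C\sqrt d\ge1/2$ for large $t$, so $d\ge c>0$.

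On the other hand, translation invariance gives

$$\|Z_t-Z_0\|\le\|\varphi'\|_{L^1}\|H_t(0)-H_0(0)\|+o(1).$$

Since $\|\varphi'\|_{L^1}=C\ell^{-1/2}$, we obtain $\|H_t(0)-H_0(0)\|\ge c\sqrt\ell$.

*Return to the lattice.* Label the marked tile 0 at time 0, and let $x_t$ be the marked tile at time $t$. The initial law has density $a_0$ with respect to the product measure, and this density is bounded above and below.

The move $\pi_x$ shifts $X_x$ and $X_{x+1}$ by $b\eta_x$. Consider the average of $X_x$ over $0\le x<t$. Its drift has mean

$$\epsilon b\,\mathsf EI_0-\epsilon/2=-c_-$$

and fluctuations $O(t^{-1/2})$, and its martingale part is $O(1)$. Also $X_x-X_z=x-z+O(\sqrt t)$ for $|x|,|z|\le Ct$. Hence $X_{\lfloor c_-t\rfloor}$ is $O(\sqrt t)$ in $L^2$ at time $t$. Tiles have length at least $1/2$, so $\|x_t-c_-t\|\le C\sqrt t$.

At fixed time, $h$ is a random walk in $x$. Split the values of $|x_t-c_-t|$ into dyadic ranges $2^i\sqrt t$, and use Doob's inequality in $L^8$ with Hölder's inequality. This gives

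$$\mathbb E|h(x_t,t)-h(\lfloor c_-t\rfloor,t)|^2\le C\sum_{i\ge0}2^i\sqrt t\,4^{-3i/4}\le C\sqrt t .$$

The right side is $o(\ell)$, and $H_t(0)=h(x_t,t)+O(1)$. Result I follows.

### C. The + mode

We use Eq. (5), without the signs $(-1)^x$. Take

$$g=\xi_0\sum_{z\ge1}\theta(z/R)\,\xi_z,\qquad R=\lambda^{-3/4},$$

where $\theta$ is smooth, equals 1 on $[0,\frac12]$, and vanishes beyond 1. Then $\langle\!\langle\hat I,g\rangle\!\rangle=\frac32q^2b$ and $\|g\|_H^2\le C(\lambda R+1/R)$.

The function $\mathsf Dg$ is linear, with an odd kernel of size $O(1/R)$ supported on $R/2-1\le|z|\le R+1$. By oddness, the constant and linear parts of $I_0$ drop out of Eq. (4). Thus $Ag\equiv\hat I\,\mathsf Dg$.

In each monomial of $\hat I$, write the rightmost factor as

$$\xi_z=\frac1M\sum_{i=1}^M\xi_{z+2i}+\sum_{i=0}^{M-1}\Big(1-\frac iM\Big)\eta_{z+2i+1},\qquad M=\lceil\lambda^{-1/2}\rceil .$$

The first sum contributes at most $C/(\lambda MR)$ to $\|Ag\|_{H^*}^2$. In the second, translate each $\eta$ to the origin. The coefficients for different $i$ are then orthogonal, so by Eq. (4) it contributes at most $CM/R$.

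Hence $\|g\|_H^2+\|Ag\|_{H^*}^2\le C\lambda^{1/4}$. Optimizing over multiples of $g$ gives $D_+\ge c\lambda^{-1/4}$ when $b\ne0$.

At $\rho=1/2$, the map $s_x\mapsto(-1)^xs_{-x}$ preserves the rates and the steady state, and interchanges the two modes. Thus $D_+=D_-$, which completes Result III.

## VI. SUMMARY

We have proved the growth law $t^{1/2}(\log t)^{1/4}$ that Ref. [1] inferred from simulations. It holds for all large times, at every common density and every nonzero asymmetry. Together with the power-law bound for the other mode, it establishes weak dynamic scaling in a fully coupled system. The map used in Sec. V C carries the results over to sublattice densities with $\rho_1+\rho_2=1$.

The mode that quadratic mode coupling classifies as diffusive is therefore logarithmically superdiffusive. The $+$ mode changes the cubic coupling by the factor $1/(1-m^2)$, which removes the density from the amplitude in Eq. (2). Its own anomalous spreading plays no part, since the proof uses only that it travels at a different speed.

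We expect $D_-(\lambda)\sim\epsilon\,(\sqrt3/4\pi)^{1/2}(\log\lambda^{-1})^{1/2}$ at every fixed $\epsilon$. We have shown this only up to a factor that tends to one with $\epsilon$.
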